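\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\B}{\operatorname{B}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\defl}{\mathrel{\mathop:}=}

\begin{document}

\title[Obstructions to isometric immersions]{Some obstructions to isometric immersions above the H\"older exponent $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $\alpha > 1/2$ the codimension needed to immerse smooth Riemannian $n$-manifolds isometrically in the class $C^{1,\alpha}$ grows at least linearly with $n$, even locally. A product of $N$ curved surfaces needs codimension at least $(2\alpha-1)N$, and a generic metric needs at least $(2\alpha-1)n/8$. Hence no Nash-Kuiper theorem with an exponent above $1/2$ holds in all dimensions with bounded codimension. In codimension one we also prove that flat hypersurfaces are ruled as soon as $\alpha > n/(2n-1)$.
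\end{abstract}

\maketitle

\section{Introduction}

All Riemannian metrics below are smooth, and $0 < \alpha \leq 1$. A \emph{$C^{1,\alpha}$ isometric immersion of codimension $p \geq 1$} of an $n$-manifold $(M,g)$ is a map $u : M \to \R^{n+p}$ whose derivative is locally $\alpha$-H\"older and satisfies $\langle \partial_i u, \partial_j u\rangle = g_{ij}$. Let $c(n,\alpha)$ be the least $p$ such that every point of every Riemannian $n$-manifold has a neighborhood with such an immersion. By the theorem of Nash and Kuiper \cite{N,K}, curvature is no obstacle to $C^1$ immersions of codimension one. Likewise $c(n,\alpha) = 1$ if $\alpha$ is small in terms of $n$, see \cite{CDS,I}. Gromov conjectured that this flexibility ends at $\alpha = \frac12$ \cite[Section~3.5.5]{G2}. The conjecture is mostly discussed for surfaces. We consider its dimension-free form:
\begin{equation}
\tag{Q}
\label{question}
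\text{Is there an $\alpha > \tfrac12$ for which $c(n,\alpha)$ stays bounded as $n \to \infty$?}
\end{equation}
The answer is no, and products of round spheres already show this.

\begin{thm}
\label{productthm}
Let $M = \Sigma_1 \times \dots \times \Sigma_N \times M'$ be a Riemannian product, where the $\Sigma_j$ are surfaces with nowhere vanishing Gauss curvature and $M'$ is arbitrary, possibly a point. If
\[
\alpha > \frac12 + \frac{p}{2N} \,,
\]
then no nonempty open subset of $M$ has a $C^{1,\alpha}$ isometric immersion of codimension $p$. In particular $c(n,\alpha) \geq (2\alpha-1)\lfloor n/2 \rfloor$.
\end{thm}

Since $(S^2)^N$ lies in $\R^{3N}$, its least codimension is exactly $N$ for $\alpha > 1 - \frac{1}{2N}$. For smooth immersions of products compare Moore \cite{M}.

The rigidity results in the literature need exponents of at least $\frac23$. Borisov \cite{B} proved that positively curved surfaces in $\R^3$ are rigid for $\alpha > \frac23$, and Conti, De Lellis and Sz\'ekelyhidi \cite{CDS} gave an analytic proof. Behr and Olbermann \cite{BO} bounded the extrinsic curvature of even-dimensional hypersurfaces with positive Pfaffian for $\alpha > \frac{n}{n+1}$. De Lellis and Inauen \cite{DI} and Cao and Inauen \cite{CI} showed that $\frac12$ is critical for the agreement of the tangential connection with the Levi-Civita connection. This excludes certain boundary values, but it does not exclude a metric. For the flexible side in higher codimension see \cite{Ka,LL}. As far as we know, the literature contains no smooth metric that fails to have local $C^{1,\alpha}$ isometric immersions in some codimension $p \geq 2$ for some $\alpha < 1$.

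The product structure can be dropped at the cost of a constant. In Definition~\ref{regulardef} we single out an open and dense set of curvature tensors, which we call regular.

\begin{thm}
\label{genericthm}
Let $\alpha > \frac12 + \frac{4p}{n}$. If the curvature tensor of an $n$-manifold $(M,g)$ is regular at $x$, then no neighborhood of $x$ has a $C^{1,\alpha}$ isometric immersion of codimension $p$. For a residual set of metrics on $M$ in the $C^\infty$ topology, no nonempty open subset of $M$ has one.
\end{thm}

Flat metrics have local immersions, so here the question is whether these can be crumpled. For hypersurfaces this leads to a better exponent.

\begin{thm}
\label{flatthm}
Let $n \geq 2$, let $U \subset \R^n$ be open and let $u : U \to \R^{n+1}$ be a $C^{1,\alpha}$ isometric immersion with
\[
\alpha > \frac{n}{2n-1} \,.
\]
Then for every closed ball $\B(x,r) \subset U$ the following hold:
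\begin{enumerate}
\item $u(\partial \B(x,r))$ is not contained in an open ball of radius $r$.
\item There is a compact set $S \subset \partial \B(x,r)$ such that $x \in \conv(S)$ and $u$ is affine on $\conv(S)$.
\end{enumerate}
In particular every point of $U$ is interior to a segment that is mapped onto a straight segment, and no closed flat $n$-manifold has a $C^{1,\alpha}$ isometric immersion into $\R^{n+1}$.
\end{thm}

For smooth maps such statements go back to Tompkins \cite{T} and to Hartman and Nirenberg \cite{HN}. For $n = 2$ the exponent is $\frac23$, and there developability is a theorem of De Lellis and Pakzad \cite{DP}. For $n \geq 3$ the exponents $\frac35, \frac47, \frac59, \dots$ lie below that of Borisov. They are upper bounds for the Nash-Kuiper theorem in codimension one, because by (1) the short map $x \mapsto x/2$ can't be approximated.

The starting point of the proofs is Z\"ust's work on maps that factor through a tree \cite{Z}. For a planar map of H\"older exponent $\alpha > \frac12$ he expresses integrals of the degree through quadratic boundary terms and cubic corrections. For a map into the Heisenberg group the quadratic terms vanish, and the cubic ones are negligible if $\alpha > \frac23$. Then all winding numbers are zero and the map collapses to a tree. The moving frame of an isometric immersion obeys relations of the same kind. In high dimension the passage to terms of higher order can be repeated many times, and each repetition improves the estimate exactly when $\alpha > \frac12$. We carry this out with differential forms, by the method of weights that Gromov \cite{G1} and Rumin \cite{R} developed for Carnot groups. The new point is to organize the corrections so that the number of unbounded factors depends on the codimension alone.

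It remains open whether $\frac12$ is the critical exponent in a fixed dimension. Our exponents reach it only as $n \to \infty$, and we prove nothing about the existence of immersions below it.

\section{Definitions and Preliminaries}

From now on $\alpha > \frac12$. For $0 < \eps < 1$ we abbreviate
\[
\delta \defl \eps^{2\alpha-1} \,, \qquad L \defl \eps^{\alpha-1} \,,
\]
so that $\delta \leq 1 \leq L$. The constants in $O(\cdot)$ don't depend on $\eps$. For $1$-forms $\omega,\eta$ with values in a Euclidean vector bundle we set $\langle \omega \wedge \eta\rangle(v,w) \defl \langle \omega(v),\eta(w)\rangle - \langle \omega(w),\eta(v)\rangle$.

Let $g$ be a metric on an open set $U \subset \R^n$, with Levi-Civita connection $\nabla$, and let $u : U \to \R^{n+p}$ be a $C^{1,\alpha}$ isometric immersion. A subscript $\eps$ denotes convolution with a standard mollifier at scale $\eps$. We write $g^\eps_{ij} \defl \langle \partial_i u_\eps, \partial_j u_\eps\rangle$. All estimates are meant on a fixed relatively compact subset of $U$ and for small $\eps$. The following lemma is due to Conti, De Lellis and Sz\'ekelyhidi \cite{CDS} and rests on the commutator estimate of \cite{CET}.

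\begin{lem}
\label{mollify}
We have $u_\eps \to u$ in $C^1$, $D^2 u_\eps = O(L)$ and $\|g^\eps - g\|_{C^1} = O(\delta)$.
\end{lem}

\begin{proof}
The first two claims are standard. For $v,w \in C^{0,\alpha}$ the function $(vw)_\eps - v_\eps w_\eps$ is unchanged if constants are subtracted from $v$ and $w$. To estimate it at $x$ we may thus assume that $v$ and $w$ are $O(\eps^\alpha)$ on $\B(x,\eps)$. Its value at $x$ is then $O(\eps^{2\alpha})$ and its derivative is $O(\eps^{2\alpha-1})$. Applied to the entries of $Du$ this gives $\|g^\eps - g_\eps\|_{C^1} = O(\delta)$. Finally $\|g_\eps - g\|_{C^1} = O(\eps)$ and $\eps \leq \delta$.
\end{proof}

So $u_\eps$ is an immersion, and the Levi-Civita connection of $g^\eps$ satisfies $\nabla^\eps = \nabla + O(\delta)$. At a given point let $\nu_1,\dots,\nu_p$ be an orthonormal basis of the normal space of $u_\eps$. For smooth vector fields $X,Y$ on $U$ define the $1$-forms
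\[
\beta(X,Y) \defl \langle d(Du_\eps X), Du_\eps Y \rangle \,, \qquad h_a(X) \defl \langle d(Du_\eps X), \nu_a \rangle \,.
\]

\begin{lem}
\label{gauss}
We have $h_a(X) = O(L)$ and
\begin{align*}
\beta(X,Y) & = g(\nabla X, Y) + O(\delta) \,, \\
d\beta(X,Y) & = -\sum_{a=1}^p h_a(X) \wedge h_a(Y) - \langle \nabla X \wedge \nabla Y\rangle_g + O(\delta) \,.
\end{align*}
\end{lem}

\begin{proof}
By the Gauss formula, $d(Du_\eps X) = Du_\eps \nabla^\eps X + \sum_a h_a(X)\nu_a$. Insert this into the definition of $\beta$ and into $d\beta(X,Y) = -\langle d(Du_\eps X) \wedge d(Du_\eps Y)\rangle$, and use Lemma~\ref{mollify}.
\end{proof}

If $X$ is kept fixed while $Y$ varies, the large parts of the forms $d\beta(X,Y)$ all lie in an ideal generated by $p$ covectors. We exploit this as in Bott's vanishing theorem for foliations \cite{Bo}.

\begin{lem}
\label{fewlarge}
Let $k \geq p$ and $0 < \eta \leq 1$. Let $q_1,\dots,q_p$ be covectors of size $O(L)$. Assume that each of the exterior forms $\omega_1,\dots,\omega_k$ is either $O(\eta)$ or equal to $\sum_a q_a \wedge s_a + O(\eta)$, with covectors $s_a = O(L)$ that may depend on the form. Then
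\[
\omega_1 \wedge \dots \wedge \omega_k = O(L^{2p}\eta^{k-p}) \,.
\]
\end{lem}

\begin{proof}
Expand the product. A term with more than $p$ factors of the type $q_a \wedge s_a$ contains some $q_a$ twice and vanishes. A term with $i \leq p$ such factors is $O(L^{2i}\eta^{k-i})$.
\end{proof}

The next lemma is the mechanism by which terms of low order are traded for terms of higher order, compare \cite{R}.

\begin{lem}
\label{raise}
Let $\cA = \bigoplus_{k,w \geq 0} \cA^k_w$ be a cochain complex, graded by the degree $k$ and by a weight $w$. Assume that $d = K + d'$, where $K$ lowers the weight by one and $d'$ does not lower it. Assume further that for all $w < m$,
\[
\cA^n_w \cap \ker K = K(\cA^{n-1}_{w+1}) \,.
\]
Then for every closed $\Phi_0 \in \cA^n$ there is a $\Psi \in \cA^{n-1}$ such that $\Phi_0 + d\Psi$ has only terms of weight at least $m$.
\end{lem}

\begin{proof}
Let $\Phi \in \cA^n$ be closed, and let $\Phi'$ be its component of lowest weight $w < m$. The component of $d\Phi$ of weight $w-1$ is $K\Phi'$, so $K\Phi' = 0$. Write $\Phi' = K\Psi'$ with $\Psi' \in \cA^{n-1}_{w+1}$. Then $\Phi - d\Psi'$ is closed and has only terms of weight at least $w+1$. Repeat this at most $m$ times, starting from $\Phi_0$.
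\end{proof}

For Theorem~\ref{flatthm} we also need two facts from representation theory. Let $W$ be a finite-dimensional real vector space. A polynomial representation of $\GL(W)$ is a sum of irreducible ones $S_\lambda W$, indexed by Young diagrams $\lambda$. The scalar $t$ acts on $S_\lambda W$ by $t^{|\lambda|}$, where $|\lambda|$ is the number of boxes. The diagram of $\Lambda^n W$ is a single column with $n$ rows. The first fact follows from the Littlewood-Richardson rule \cite[Lecture~6]{FH}:
\begin{equation}
\label{lr}
\text{the diagram of each irreducible summand of } S_\lambda W \otimes S_\mu W \text{ contains } \lambda \,.
\end{equation}
Let $E$ be the exterior algebra of $W \oplus \Lambda^2 W$. For $v,w \in W$ we write $\pi(v)$ and $\theta(v,w)$ for the generators given by $v$ and $v \wedge w$. Both have degree one. Let $K$ be the $\GL(W)$-equivariant antiderivation with
\begin{equation}
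\label{freedifferential}
K\pi(v) = 0 \,, \qquad K\theta(v,w) = \pi(v) \wedge \pi(w) \,.
\end{equation}
Then $(E,K)$ is the cochain complex of a free nilpotent Lie algebra of step two. The second fact is part of the computation of its cohomology.

\begin{thm}[{\cite{JW,S}}]
\label{selfconjugate}
If $S_\lambda W$ occurs in the cohomology of $(E,K)$, then $\lambda$ is equal to its transpose.
\end{thm}

\section{Construction of the obstruction}

In this section we build forms out of $u_\eps$ whose integral is equal to one by Stokes' theorem, but which tend to zero uniformly by Lemma~\ref{fewlarge}.

\subsection{Products of surfaces}

On a product the form can be written down explicitly. What matters is that one vector field $X$ detects the curvature of all factors at once.

\begin{proof}[Proof of Theorem~\ref{productthm}]
Note that $p < N$ because $\alpha \leq 1$. Assume that there is an immersion $u$ as in the statement. We may take its domain to be a product $D_1 \times \dots \times D_N \times D'$ of coordinate balls. Choose an orthonormal frame $X_j,Y_j$ on $D_j$ and let $\gamma_j$ be its connection form, so that
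\[
\nabla X_j = \gamma_j Y_j \,, \qquad \nabla Y_j = -\gamma_j X_j \,.
\]
Up to sign, $d\gamma_j$ is the Gauss curvature times the area form. Hence there is a function $\varphi_j \in C_c^\infty(D_j)$ with $\int_{D_j} \varphi_j \, d\gamma_j = 1$. We regard all these objects as defined on the product and put
\[
X \defl X_1 + \dots + X_N \,, \qquad \beta_j \defl \beta(X,Y_j) \,.
\]
Since $\nabla X = \sum_k \gamma_k Y_k$, we have $g(\nabla X,Y_j) = \gamma_j$. Since each $Y_k$ is orthogonal to $X_j$, we also have $\langle \nabla X \wedge \nabla Y_j\rangle_g = 0$. Lemma~\ref{gauss} therefore shows that
\begin{align}
\nonumber
\omega_j & \defl \varphi_j \, d\gamma_j + d\bigl(\varphi_j(\beta_j - \gamma_j)\bigr) = \varphi_j \, d\beta_j + d\varphi_j \wedge (\beta_j - \gamma_j) \\
\label{omegaj}
& = -\varphi_j \sum_{a=1}^p h_a(X) \wedge h_a(Y_j) + O(\delta) \,.
\end{align}

Fix a slice $D \defl D_1 \times \dots \times D_N \times \{x'\}$. The form $\varphi_j \, d\gamma_j$ is closed because it is pulled back from a surface, and so $\omega_j$ is closed too. Both forms, as well as $\varphi_j(\beta_j - \gamma_j)$, vanish unless the $j$th coordinate lies in $\spt(\varphi_j)$. If we replace the factors $\omega_j$ by $\varphi_j \, d\gamma_j$ one at a time, their product thus changes by differentials of forms with compact support in $D$. Consequently
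\[
\int_D \omega_1 \wedge \dots \wedge \omega_N = \prod_{j=1}^N \int_{D_j} \varphi_j \, d\gamma_j = 1 \,.
\]
The integrand is supported in a fixed compact set. By \eqref{omegaj} and Lemma~\ref{fewlarge} it is bounded by a constant times
\[
L^{2p}\delta^{N-p} = \eps^{(2\alpha-1)N - p} \,.
\]
This tends to zero with $\eps$, a contradiction. For the bound on $c(n,\alpha)$ take $M = (S^2)^N \times \R^{n-2N}$ with $N = \lfloor n/2 \rfloor$.
\end{proof}

\subsection{Generic curvature}

Let $N \defl \lfloor n/2 \rfloor$ and $m \defl \lceil N/2 \rceil$. Consider the exterior algebra generated by $dx_1,\dots,dx_n$ and further generators $t_1,\dots,t_N$ of degree one. Let $\Lambda^{a,c}$ be the span of the monomials with $a$ factors $dx_i$ and $c$ factors $t_j$. A tuple $\Omega = (\Omega_1,\dots,\Omega_N)$ of constant $2$-forms on $\R^n$ defines an antiderivation $K_\Omega$ by $K_\Omega \, dx_i = 0$ and $K_\Omega t_j = \Omega_j$. Clearly $K_\Omega^2 = 0$.

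\begin{defi}
\label{regulardef}
The tuple $\Omega$ is \emph{regular} if the sequence
\[
\Lambda^{a-2,c+1} \xrightarrow{K_\Omega} \Lambda^{a,c} \xrightarrow{K_\Omega} \Lambda^{a+2,c-1}
\]
is exact whenever $a - c > n - N$. A curvature tensor $R$ is \emph{regular} if there are vectors $X,Y_1,\dots,Y_N$ for which the forms $\Omega_j = g(R(\cdot,\cdot)X,Y_j)$ make up a regular tuple.
\end{defi}

This does not depend on the choice of linear coordinates.

\begin{lem}
\label{opendense}
The regular tensors form an open and dense subset of the space of algebraic curvature tensors on $\R^n$.
\end{lem}

\begin{proof}
Exactness means that the ranks of the two maps add up to at least $\dim \Lambda^{a,c}$. So the tuples that are not regular form an algebraic set, and this gives openness. For fixed $X,Y_j$ the tuple depends linearly on $R$. For density it is therefore enough to find one regular tensor.

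Take the curvature tensor of $(S^2)^N \times \R^{n-2N}$, with $X$ and $Y_j$ as in the previous proof. In suitable coordinates $\Omega_j = dx_{2j-1} \wedge dx_{2j}$. The complex is then a tensor product of $n - N$ complexes. Of these, $N$ are copies of the exterior algebra on $dx,dy,t$ with $t \mapsto dx \wedge dy$, whose cohomology is spanned by
\[
1, \quad dx, \quad dy, \quad t \wedge dx, \quad t \wedge dy, \quad t \wedge dx \wedge dy \,.
\]
For odd $n$ the remaining one is spanned by $1$ and $dx_n$. All these classes satisfy $a - c \leq 1$. By the K\"unneth formula there is no cohomology with $a - c > n - N$.
\end{proof}

Regularity provides a substitute for the product $\omega_1 \wedge \dots \wedge \omega_N$. Let $B$ be the open unit ball in $\R^n$. Let $\cA$ be the graded commutative algebra of polynomials in $t_1,\dots,t_N$ and in variables $b_1,\dots,b_N$ of degree two, whose coefficients are smooth forms with compact support in $B$. We extend the exterior derivative to $\cA$ by
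\[
dt_j = b_j - \Omega_j \,, \qquad db_j = 0 \,.
\]
The weight of a monomial is the total number of its factors $t_j$ and $b_j$.

\begin{lem}
\label{testform}
Let $\Omega$ be regular and $\varphi \in C_c^\infty(B)$. Then there is a $\Psi \in \cA^{n-1}$ such that $\Phi \defl \varphi \, dx_1 \wedge \dots \wedge dx_n + d\Psi$ has only terms of weight at least $m$.
\end{lem}

\begin{proof}
We have $d = -K_\Omega + d'$, where $K_\Omega$ is extended linearly over functions and over the $b_j$, and $d'$ preserves the weight. Consider a monomial of degree $n$ and weight $w < m$, with $a$ factors $dx_i$, $c$ factors $t_j$ and $e$ factors $b_j$. Then $a + c + 2e = n$ and $c + e = w$, so that
\[
a - c = n - 2w > n - N \,.
\]
By regularity, $K_\Omega$ has a linear right inverse on $\Lambda^{a,c} \cap \ker K_\Omega$. Apply it pointwise to the coefficient of each monomial in the $b_j$. This preserves smoothness and supports, so the assumptions of Lemma~\ref{raise} hold.
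\end{proof}

We evaluate $\Phi$ on a ball that shrinks with $\eps$.

\begin{proof}[Proof of Theorem~\ref{genericthm}]
Since $4m \geq n-1$ and $p \geq 1$, the assumption on $\alpha$ implies
\begin{equation}
\label{exponent}
(m+p)(\alpha - \tfrac12) > p \,.
\end{equation}
In particular $m > p$. Assume that $u$ is an immersion near $x$ as in the statement, and use normal coordinates centered at $x$. Let $X$, $Y_j$ and $\Omega$ be as in Definition~\ref{regulardef}. Extend the vectors to fields with constant coefficients, so that $\nabla X$ and $\nabla Y_j$ vanish at the origin. The form $\gamma_j \defl g(\nabla X,Y_j)$ then vanishes at the origin as well, and
\[
d\gamma_j = g(R(\cdot,\cdot)X,Y_j) - \langle \nabla X \wedge \nabla Y_j\rangle_g
\]
is equal to $\Omega_j$ there. Hence the linear part $\ell_j$ of the Taylor expansion of $\gamma_j$ satisfies $d\ell_j = \Omega_j$.

Put $r \defl \delta^{1/2} = \eps^{\alpha - 1/2}$ and $\beta_j \defl \beta(X,Y_j)$. On the ball of radius $r$ we have $\gamma_j - \ell_j = O(r^2)$ and $\nabla X, \nabla Y_j = O(r)$. On this ball Lemma~\ref{gauss} thus gives
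\begin{equation}
\label{onsmallball}
\beta_j - \ell_j = O(r^2) \,, \qquad d\beta_j = -\sum_{a=1}^p h_a(X) \wedge h_a(Y_j) + O(r^2) \,.
\end{equation}
Let $s_r$ be the dilation by $r$, and substitute
\[
t_j \mapsto r^{-2}s_r^*(\beta_j - \ell_j) \,, \qquad b_j \mapsto r^{-2}s_r^* \, d\beta_j \,.
\]
Because $s_r^*\Omega_j = r^2\Omega_j$, this defines a homomorphism from $\cA$ to the compactly supported forms on $B$ that commutes with $d$. Fix $\varphi \in C_c^\infty(B)$ with integral one, take $\Phi$ from Lemma~\ref{testform}, and let $\Phi^\eps$ be its image. Then $\int_B \Phi^\eps = 1$ by Stokes' theorem.

By \eqref{onsmallball} the image of $t_j$ is $O(r)$. The image of $b_j$ has at $y \in B$ the same coefficients as $d\beta_j$ has at $ry$. The polynomial $\Phi$ does not depend on $\eps$, and each of its monomials has at least $m$ factors of these two kinds. So Lemma~\ref{fewlarge} with $\eta = r$ bounds $\Phi^\eps$ by a constant times
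\[
L^{2p}r^{m-p} = \eps^{(m+p)(\alpha-1/2) - p} \,.
\]
By \eqref{exponent} this tends to zero, a contradiction.

For the last statement fix a point of $M$. We can add any small algebraic curvature tensor to the curvature at this point by a small perturbation of $g$ that is quadratic in coordinates near the point. By Lemma~\ref{opendense} the metrics with regular curvature at the point therefore form an open and dense set. Intersect these sets over a countable dense subset of $M$.
\end{proof}

\section{Flat hypersurfaces}

Without curvature, the nonzero integral has to come from a mapping degree. We first rewrite this degree on the space of Euclidean frames.

\subsection{Integration with higher order terms}

Let $\cF = \R^{n+1} \times \operatorname{O}(n+1)$ be the manifold of tuples $(e_0;e_1,\dots,e_n,\nu)$, where $e_0 \in \R^{n+1}$ is arbitrary and $e_1,\dots,e_n,\nu$ is an orthonormal basis. In this section $j,k$ run from $1$ to $n$ and $a,b$ from $0$ to $n$. Define
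\[
\pi_a \defl \langle de_a,\nu\rangle \,, \qquad \theta_{ja} \defl \langle de_a,e_j\rangle \,, \qquad \theta_{0j} \defl -\theta_{j0} \,, \qquad \theta_{00} \defl 0 \,.
\]
The matrix $(\theta_{ab})$ is skew-symmetric, and the forms $\pi_a$ and $\theta_{ab}$ with $a < b$ make up a coframe on $\cF$. From $de_a = \sum_k \theta_{ka}e_k + \pi_a\nu$ and $d\nu = -\sum_k \pi_k e_k$ we get
\begin{equation}
\label{structure}
d\pi_a = \sum_k \theta_{ka} \wedge \pi_k \,, \qquad d\theta_{ab} = \pi_a \wedge \pi_b + \sum_k \theta_{ka} \wedge \theta_{kb} \,.
\end{equation}
The functions $y_j \defl \langle e_0,e_j\rangle$ and $z \defl \langle e_0,\nu\rangle$ satisfy
\begin{equation}
\label{dy}
dy_j = \theta_{j0} + \sum_k y_k\theta_{kj} + z\pi_j \,.
\end{equation}
We write $y \defl (y_1,\dots,y_n)$.

Let $W$ be a vector space with basis $w_0,\dots,w_n$, and let $E$ be the algebra of Theorem~\ref{selfconjugate}. Setting $\pi(w_a) = \pi_a$ and $\theta(w_a,w_b) = \theta_{ab}$ identifies the differential forms on $\cF$ with $C^\infty(\cF) \otimes E$. The weight of a monomial is now the number of its factors $\theta_{ab}$. The complex $(E,K)$ has too much cohomology for our purpose, so we pass to a part of it. Let $E^\sharp \subset E$ be the sum of all irreducible subrepresentations whose diagram has at least $n$ rows.

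\begin{lem}
\label{manyrows}
The space $E^\sharp$ has the following properties:
\begin{enumerate}
\item It is an ideal of $E$ and is preserved by $K$ and by $d$.
\item The form $dy_1 \wedge \dots \wedge dy_n$ lies in $C^\infty(\cF) \otimes E^\sharp$.
\item The complex $(E^\sharp,K)$ has no cohomology of degree $n$ and weight less than $n-1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Multiplication $E \otimes E^\sharp \to E$ is equivariant, so $E^\sharp$ is an ideal by \eqref{lr}. It is preserved by the equivariant map $K$. For $v \in W$ let $D_v$ be the antiderivation of $E$ with
\[
D_v\pi(w) = \theta(v,w) \wedge \pi(v) \,, \qquad D_v\theta(w,w') = \theta(v,w) \wedge \theta(v,w') \,.
\]
It is quadratic in $v$ and defines an equivariant linear map $\operatorname{Sym}^2 W \otimes E \to E$. Hence $D_v E^\sharp \subset E^\sharp$, again by \eqref{lr}. By \eqref{freedifferential} and \eqref{structure} we have $d = K + \sum_k D_{w_k}$ on $E$.

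(2) Fix a point of $\cF$ and let $v \defl w_0 - \sum_k y_k w_k$. Then \eqref{dy} reads $dy_j = \theta(w_j,v) + z\pi(w_j)$. For arbitrary $v_1,\dots,v_n,v \in W$, the coefficient of $z^{n-i}$ in
\[
\bigl(\theta(v_1,v) + z\pi(v_1)\bigr) \wedge \dots \wedge \bigl(\theta(v_n,v) + z\pi(v_n)\bigr)
\]
is multilinear and alternating in $v_1,\dots,v_n$, and homogeneous of degree $i$ in $v$. It is therefore a value of an equivariant map $\Lambda^n W \otimes \operatorname{Sym}^i W \to E$. By \eqref{lr} the image of such a map lies in $E^\sharp$.

(3) On elements of degree $n$ and weight $c$ the scalar $t$ acts by $t^{n+c}$. So a summand $S_\lambda W$ of the cohomology in this bidegree has $|\lambda| = n + c$. Since $E^\sharp$ is a direct summand of the complex $(E,K)$, Theorem~\ref{selfconjugate} shows that $\lambda$ is equal to its transpose. Its first column has at least $n$ boxes, and hence so has its first row. Thus $|\lambda| \geq 2n-1$ and $c \geq n-1$.
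\end{proof}

\begin{prop}
\label{degreeform}
Let $\rho > 0$ and let $\varphi \in C^\infty(\R^n)$ be supported in $\B(0,\rho)$. Then there is an $(n-1)$-form $\Psi$ on $\cF$, supported in $\{|y| \leq \rho\}$, such that every monomial of
\[
\Phi \defl \varphi(y) \, dy_1 \wedge \dots \wedge dy_n + d\Psi
\]
contains at most one factor $\pi_a$.
\end{prop}

\begin{proof}
Let $\cA$ consist of the forms in $C^\infty(\cF) \otimes E^\sharp$ with support in $\{|y| \leq \rho\}$. By Lemma~\ref{manyrows}(1) this is a subcomplex of the de Rham complex. By (2) it contains the closed form $\varphi(y) \, dy_1 \wedge \dots \wedge dy_n$. Extend $K$ linearly over functions. Then $d - K$ does not lower the weight, by \eqref{structure}. By (3), $K$ has a linear right inverse on the $K$-closed elements of $E^\sharp$ of degree $n$ and weight less than $n-1$. Using it pointwise, we see that Lemma~\ref{raise} applies with $m = n-1$.
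\end{proof}

For $n = 2$ one can take $\Psi = -\varphi(y)z^2\theta_{12}$. The terms $\theta \wedge \pi$ that remain have size $\eps^{3\alpha-2}$ in the proof below, and they play the role of the cubic boundary terms in \cite{Z}.

\subsection{Rulings}

It remains to pull $\Phi$ back by a frame adapted to $u_\eps$.

\begin{proof}[Proof of Theorem~\ref{flatthm}]
Assume that (1) fails. After translations and a rescaling, the ball is $B = \B(0,1)$ and $|u| < 1 - 2\rho$ on $\partial B$ for some $\rho > 0$. For small $\eps$ define $F_\eps = (e_0;e_1,\dots,e_n,\nu) : B \to \cF$ by
\[
e_j \defl \sum_k \bigl((g^\eps)^{-1/2}\bigr)_{kj}\,\partial_k u_\eps \,, \qquad e_0 \defl \sum_j x_j e_j - u_\eps \,,
\]
where $\nu$ is a smooth unit normal of $u_\eps$. The images $F_\eps(B)$ lie in a compact set that does not depend on $\eps$.

By Lemma~\ref{mollify}, $(g^\eps)^{-1/2}$ differs from the identity by $O(\delta)$ in $C^1$. The products $\langle \partial_i\partial_j u_\eps,\partial_k u_\eps\rangle$ are Christoffel symbols of $g^\eps$ and hence are $O(\delta)$. So the tangential part of $de_j$ is $O(\delta)$ and its normal part is $O(L)$. The same holds for
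\[
de_0 = \sum_j x_j \, de_j + \sum_j (e_j - \partial_j u_\eps) \, dx_j \,.
\]
Therefore
\begin{equation}
\label{framesize}
F_\eps^*\theta_{ab} = O(\delta) \,, \qquad F_\eps^*\pi_a = O(L) \,.
\end{equation}

We have $y_j \circ F_\eps = x_j - \langle u_\eps,e_j\rangle$, and so $|y \circ F_\eps(x) - x| \leq |u_\eps(x)| < 1 - 2\rho$ on $\partial B$. The linear homotopy from $y \circ F_\eps$ to the identity thus keeps $\partial B$ outside $\B(0,2\rho)$. Hence $y \circ F_\eps$ has degree one at every point of $\B(0,\rho)$. Choose $\varphi$ with integral one in Proposition~\ref{degreeform}. Since $F_\eps^*\Psi$ vanishes near $\partial B$,
\[
\int_B F_\eps^*\Phi = \int_{\R^n} \varphi(q) \deg(y \circ F_\eps,B,q) \, dq = 1 \,.
\]
But by \eqref{framesize} the integrand is bounded by a constant times
\[
L\delta^{n-1} = \eps^{(2n-1)\alpha - n} \,,
\]
which tends to zero. This proves (1).

For (2) let $A(x') \defl u(x) + Du(x)(x'-x)$, which is an affine isometric embedding, and let
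\[
S \defl \{x' \in \partial\B(x,r) : |u(x') - u(x)| = r\} \,.
\]
The map $u$ is $1$-Lipschitz on $\B(x,r)$. For $x' \in S$ it therefore maps $[x,x']$ isometrically onto a segment, and so $u = A$ on $S$.

Assume that $x \notin \conv(S)$, which includes the case that $S$ is empty. Then $u(x) \notin \conv(u(S))$. So there are a vector $v$ and a neighborhood $V$ of $S$ in $\partial\B(x,r)$ with $\langle u(x') - u(x),v\rangle \geq 1$ for $x' \in V$. On the rest of the sphere, $|u(x') - u(x)|$ is bounded by a constant smaller than $r$. For small $t > 0$ it follows that $|u(x') - u(x) - tv| < r$ on the whole sphere, contradicting (1). Hence $x \in \conv(S)$.

Now let $x' = \sum_i \lambda_i x^{(i)}$ be a convex combination of points $x^{(i)} \in S$. Then $|u(x') - A(x^{(i)})| \leq |x' - x^{(i)}| = |A(x') - A(x^{(i)})|$ for all $i$, and so
\[
|u(x') - A(x')|^2 = \sum_i \lambda_i \Bigl(|u(x') - A(x^{(i)})|^2 - |A(x') - A(x^{(i)})|^2\Bigr) \leq 0 \,.
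\]
Thus $u = A$ on $\conv(S)$, which proves (2).

Since $x \notin S$, the point $x$ is not an extreme point of $\conv(S)$. It is therefore interior to a segment on which $u$ is affine. Finally, an immersion of a closed flat manifold lifts to a bounded immersion of $\R^n$, and this contradicts (1) for large $r$.
\end{proof}

\end{document}
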